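\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{reduction}[theorem]{Reduction}
\newtheorem*{thmun}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{Rk}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Gal}{\operatorname{Gal}}
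\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\alg}{{\rm alg}}

\title{Commuting algebraic functions and correspondences on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorem of Fatou, Julia and Ritt on commuting rational functions to algebraic functions. Two commuting algebraic power series whose iterates satisfy no relation come, after an algebraic change of variable, either from affine maps of the plane or from Hecke correspondences on an arithmetic curve. More generally, two commuting automorphisms of a field of transcendence degree one in characteristic zero, which may move the constants, preserve an orbifold structure unless some nontrivial product of their powers fixes a nonconstant function. By means of an analogue of the skew twists of Medvedev and Scanlon we pass from this theorem to commuting correspondences on curves.

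As consequences, we determine the functions which admit algebraic multiplication theorems for two independent multipliers, and we show that a solution of a non-exceptional first order algebraic difference equation satisfies no algebraic difference equation for an independent operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi,\psi \in z\CC[[z]]$ be nonzero power series, algebraic over $\CC(z)$, for which $\phi\circ\psi=\psi\circ\phi$. Our goal is to describe such pairs, and along with them the pairs of commuting correspondences on an algebraic curve. We treat both questions as instances of a third. We take a field $L$ of transcendence degree one over an algebraically closed field $k$ of characteristic zero, and describe the pairs of commuting automorphisms of $L$ which map $k$ to itself, without asking that they fix $k$ pointwise.

For rational functions the answer is a century old. By the work of Fatou~\cite{Fa}, Julia~\cite{Ju} and Ritt~\cite{Ri}, commuting rational functions of degree at least two with no common iterate are power maps, Chebyshev maps or Latt\`es maps. Eremenko~\cite{Er} gave a proof in the language of orbifolds, and Pakovich~\cite{Pa1} analysed the pairs with a common iterate. Nie and Zhao~\cite{NZ} have recently extended the classification to rational functions twisted by field automorphisms. Commuting correspondences were studied by Veselov~\cite{Ve} as multivalued integrable maps, and further examples were constructed by Zefirov~\cite{Ze}. We know of no earlier classification which allows multivalued maps. There is a new phenomenon to account for, namely the commutativity of Hecke correspondences. By theorems of Margulis and Mochizuki~\cite{Ma,Mo}, correspondences are well understood once they are known to be \'etale. The difficulty is to show that commutativity forces them to be \'etale.

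Our strategy has parallels in the work of Medvedev and Scanlon~\cite{MS} on skew-invariant curves. They regard a polynomial as an automorphism of a difference field, cut it into factors, and account for invariant curves by two moves: swapping adjacent factors, and the \emph{skew twist} $a\circ b\mapsto b^\sigma\circ a$. Away from the special polynomials, ramification restricts these moves so severely that little survives besides iteration. Their proof rests on Ritt's explicit list of swaps between polynomials, and there is no such list for algebraic functions. Our results are therefore wider in scope than those of~\cite{MS,NZ} but less explicit: we obtain no degree bounds, and we say nothing more about pairs whose iterates do satisfy a relation.

The main technical point is a substitute for Ritt's decompositions. The automorphism group of $k(t)^\alg$ is locally compact, and Willis's theory of tidy subgroups~\cite{Wi04} supplies a curve on which the correspondences attached to our two automorphisms can be factored and swapped freely within each of finitely many sectors of $\ZZ^2$. That this theory bears on difference fields was observed by Chatzidakis and Hrushovski~\cite{CH12}. We then follow a random point of the curve through the swaps. If ramification appears far from the origin of $\ZZ^2$, it must appear along a whole line segment. This confines a long stretch of a random orbit to a fixed finite set, an event of exponentially small probability. Summing these probabilities produces an orbifold.

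To state the results, recall that an \emph{orbifold} is a smooth projective curve $X$ with a weight function $\nu:X\to\ZZ_+\cup\{\infty\}$ equal to $1$ off a finite set. A correspondence on $X$ is \emph{\'etale} if, for suitable weights on its normalization, both projections are coverings of orbifolds.

There are three sources of commuting pairs. First, $\phi$ and $\psi$ may have a common iterate. Secondly, if $(X,\nu)$ is a quotient of $\CC$ by a discrete group $\Gamma$, then each affine map commensurating $\Gamma$ induces an \'etale correspondence, which we call \emph{affine}. The classical examples are of this kind. Thirdly, if $(X,\nu)$ is the quotient of the unit disc by an arithmetic lattice $\Gamma$, then the commensurator of $\Gamma$ induces the \emph{Hecke correspondences}. The stabilizer of a CM point in the commensurator is an abelian group of infinite rank, and it gives many commuting algebraic germs. Any example may be disguised by an algebraic change of variable. Our main theorem, Theorem~\ref{main}, has the following special case.

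\begin{thmun}[Theorem~\ref{germs}]
Let $\phi,\psi\in z\CC[[z]]$ be nonzero commuting algebraic power series for which the series $\phi^{\circ m}\circ\psi^{\circ n}$, $(m,n)\in\NN^2$, are pairwise distinct. Then there are an orbifold $(X,\nu)$ and a nonconstant algebraic germ $h:(\CC,0)\to X$ such that $(h,h\circ\phi)$ and $(h,h\circ\psi)$ are branches of two affine correspondences, or of two Hecke correspondences, on $(X,\nu)$.
\end{thmun}

When two correspondences commute as relations, no pair of commuting branches is given. We construct one by iterating skew twists and passing to a limit.

\begin{thmun}[Theorems~\ref{global} and~\ref{symmetric}]
Let $S$ and $T$ be correspondences on a complex curve $X$ with $S\circ T=T\circ S$ as sets. Suppose that one of the following holds.
\begin{itemize}
\item No two of the $S^{m}\circ T^{n}$ share a component, and for each $n$ the curve of $T$-orbits of length $n$ is irreducible.
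\item Both $S$ and $T$ are symmetric, infinitely many curves occur as components of the iterates of each, and only finitely many occur for both.
\end{itemize}
Then there is a nonconstant map from $X$ to an orbifold under which the images of $S$ and $T$ are \'etale.
\end{thmun}

The second case covers the classical modular correspondences of coprime levels. If the irreducibility hypothesis in the first case is dropped, we prove less: every component of $S\circ T$ is still related to an \'etale correspondence by an algebraic change of variable, but we do not show that one change of variable serves for all components.

We give two applications. The first concerns multiplication theorems. Algebraic relations between Poincar\'e functions of rational maps were classified by Pakovich~\cite{Pa2}. When the multiplication theorems are only algebraic, automorphic functions appear.

\begin{thmun}[Theorem~\ref{mult}]
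Let $\lambda,\mu\in\CC^\times$ be multiplicatively independent, and let $f\in\CC((z))$ be nonconstant with $f(\lambda z)$ and $f(\mu z)$ algebraic over $\CC(f(z))$. Then $f$ is an algebraic function of $F(cz^r)$ for some $c\in\CC^\times$ and $r\in\QQ_{>0}$, where $F$ is the identity, the exponential, a Weierstrass function, or an automorphic function for an arithmetic lattice in the unit disc.
\end{thmun}

The second concerns two independent difference operators $\sigma$ and $\tau$, such as $z\mapsto z^2$ and $z\mapsto z^3$. Medvedev, Nguyen and Scanlon~\cite{MNS} showed, under two auxiliary hypotheses on the ambient field, that a transcendental solution of $\sigma(f)=P(f)$ satisfies no algebraic $\tau$-difference equation when $P$ is a non-exceptional polynomial. Linear equations are treated in~\cite{ADHW}. In Theorem~\ref{independence} we remove the auxiliary hypotheses and allow any equation $P(f,\sigma(f))=0$ for which $\sigma$ preserves no orbifold structure.

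Here is the plan. Section~\ref{coarse} translates the problem into the language of field automorphisms and states the main theorem. Its proof fills the next three sections, which deal with decompositions (Section~\ref{decomp}), finite orbits (Section~\ref{finite}) and ramification (Section~\ref{ram}). Section~\ref{classification} contains the classification of commuting functions and correspondences, and Section~\ref{applications} contains the applications.

\section{Coarse structure of commuting pairs}
\label{coarse}

In this section we express correspondences and orbifolds in terms of a single group, recall what we need about such groups, and state the main theorem.

\subsection{Correspondences and automorphisms}

\begin{nota}
The field $k$ is algebraically closed of characteristic zero, and $\Omega$ is an algebraic closure of $k(t)$. A \emph{function field} is a field $k\subsetneq K\subseteq\Omega$ finitely generated over $k$. We write $X_K$ for its smooth projective curve and set $U_K:=\Gal(\Omega/K)$. We let $G^*$ be the group of automorphisms $g$ of $\Omega$ with $g(k)=k$, and $G:=\Aut(\Omega/k)$.
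\end{nota}

The groups $U_K$ form a basis of neighbourhoods of the identity for a totally disconnected, locally compact group topology on $G$, and $G^*$ acts on $G$ by conjugation. By Galois theory, every compact open subgroup of $G$ is some $U_K$. We call a subset of $G$ \emph{bounded} if it is relatively compact.

\begin{definition}
A \emph{correspondence} on a curve $X$ is a nonempty reduced curve in $X\times X$ with no horizontal or vertical component. Correspondences are composed as relations, and $T^n$ is the $n$-fold composite. We call $T$ \emph{symmetric} if it equals its converse, and \emph{totally irreducible} if for every $n$ the curve
$$\{(x_0,\ldots,x_n)\in X^{n+1} : (x_i,x_{i+1})\in T \text{ for all } i<n\}$$
is irreducible.
\end{definition}

Let $X=X_K$ and $U=U_K$, and let $\xi\in X(\Omega)$ be the point given by the inclusion of $K$. The group $G$ acts transitively on the nonconstant $\Omega$-points of any irreducible curve over $k$. So $gU\mapsto g\xi$ identifies $G/U$ with $X(\Omega)\smallsetminus X(k)$. For a correspondence $T$, the set
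$$[T]:=\{g\in G:(\xi,g\xi)\in T\}$$
is a union of double cosets of $U$, one for each component of $T$, and $[S\circ T]=[T][S]$. We say that $g\in G$ \emph{defines} the irreducible correspondence $T$ with $[T]=UgU$. This point of view is close to the generic graphs of Krishnamoorthy~\cite{Kr}.

\subsection{Orbifolds}

\begin{definition}
Let $(X_1,\nu_1)$ and $(X_2,\nu_2)$ be orbifolds. A pair of nonconstant maps $\pi_i:Y\to X_i$ from a smooth projective curve, with ramification indices $e_i$, is \emph{\'etale} if
$$\nu_1(\pi_1y)/e_1(y)=\nu_2(\pi_2y)/e_2(y)\in\ZZ_+\cup\{\infty\}\qquad\text{for all }y\in Y.$$
A correspondence on an orbifold is \'etale if this holds for the normalization of each component.
\end{definition}

Over $\CC$, the only orbifolds with no uniformization are the spheres whose weights are $1$ off two points, and are finite and unequal at those two. Replacing the two weights by their greatest common divisor loses no \'etale correspondences, so we may ignore these.

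\begin{fact}[Uniformization, and Margulis {\cite[Chapter IX]{Ma}}; see~\cite{Mo}]
\label{uniformization}
For any other complex orbifold $(X,\nu)$ there is a Galois covering $\theta:\DD\to X\smallsetminus\nu^{-1}(\infty)$, ramified to order $\nu(x)$ above each $x$, where $\DD$ is the sphere, the plane or the disc. Let $\Gamma$ be its group. The irreducible \'etale correspondences are the curves parametrized by $w\mapsto(\theta(w),\theta(\alpha w))$ with $\alpha\in\Aut(\DD)$ commensurating $\Gamma$. If $\DD$ is the disc, then $\Gamma$ is a lattice, and it has finite index in its commensurator unless it is arithmetic.
\end{fact}

We need a version of this notion which does not refer to a particular curve. A \emph{place} is a valuation ring $v$ with $k\subseteq v\subsetneq\Omega$ and fraction field $\Omega$. The group $U_K$ acts transitively on the places above each point of $X_K$. The stabilizer $I_K(v)$ of $v$ in $U_K$ is its inertia group, and is isomorphic to $\widehat{\ZZ}$. For $K\subseteq K'$, the index $[I_K(v):I_{K'}(v)]$ is the ramification index of $K'/K$ at $v$.

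\begin{definition}
The \emph{orbifold structure} defined by $(X_K,\nu)$ is the function $J$ which assigns to a place $v$ above $x\in X_K$ the open subgroup of index $\nu(x)$ in $I_K(v)$, or the trivial group if $\nu(x)=\infty$. We write $J\subseteq J'$ if $J(v)\subseteq J'(v)$ for all $v$. The group $G^*$ acts on orbifold structures by $(gJ)(gv):=gJ(v)g^{-1}$.
\end{definition}

Thus $gJ$ is defined by $X_{gK}$ with the transported weights. As $U_K$ preserves $J$, the stabilizer of $J$ in $G$ is open.

\begin{lemma}
\label{orbi}
Let $J$ be defined by $(X_K,\nu)$, and let $K'$ be a function field.
\begin{enumerate}
\item An element $g\in G^*$ preserves $J$ if and only if $X_K\leftarrow X_{K\cdot gK}\to X_{gK}$ is \'etale.
\item If $U_{K'}$ preserves $J$, then $J$ is defined on the curve of a subfield of $K'$.
\item If $J'$ is defined on $X_{K'}$, then $\{v:J(v)\neq J'(v)\}$ is the set of all places above a finite subset of $X_{KK'}$.
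\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions in (1) say that $J(v)$ and $(gJ)(v)$ are the same subgroup of $I_K(v)\cap I_{gK}(v)$ for every $v$.

For (2), the groups $J(v)$ generate a subgroup of $U_K$ whose closure $N$ is normalized by $U_{K'}$. Hence $U_{K'}N=U_{K_1}$ for a function field $K_1\subseteq K'$. This group preserves $J$ and contains every $J(v)$. So $[I_{K_1}(v):J(v)]$ depends only on the point of $X_{K_1}$ below $v$. It equals $1$ whenever $\nu=1$ and $KK_1$ is unramified over both $K$ and $K_1$ at $v$, which excludes finitely many points.

The set in (3) is $U_{KK'}$-invariant, and for the same reason it lies above finitely many points.
\end{proof}

\subsection{Tidy subgroups}

Let $\Lambda$ be a totally disconnected, locally compact group. The \emph{scale} $s(h)$ of an automorphism $h$ of $\Lambda$ is the minimum of $[h(V):h(V)\cap V]$ over the compact open subgroups $V$, and $V$ is \emph{tidy} for $h$ if it attains the minimum. For $g\in\Lambda$ and $V$ compact open, put
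$$V_\pm:=\bigcap_{n\geq0}g^{\pm n}Vg^{\mp n},\qquad V_0:=V_+\cap V_-.$$
One says that $V$ is \emph{tidy above} for $g$ if $V=V_-V_+$.

\begin{fact}[Willis, {\cite[Lemma 1]{Wi94}} and {\cite[Lemma 2.6]{Wi04}}]
\label{tidy}
Let $g\in\Lambda$.
\begin{enumerate}
\item For each compact open subgroup $W$ there is an $r\in\NN$ such that $\bigcap_{i=0}^r g^iWg^{-i}$ is tidy above for $g$.
\item If $V$ is tidy for conjugation by $g$, $u\in V$, and $\{g^nug^{-n}:n\in\ZZ\}$ is relatively compact, then $u\in V_0$.
\end{enumerate}
\end{fact}

\begin{fact}
\label{flat}
Let $H$ be a group of automorphisms of $\Lambda$.
\begin{enumerate}
\item \textup{(Shalom and Willis, \cite[Theorem 4.9]{SW})} Suppose that a normal subgroup $H_0$ of $H$ stabilizes a compact open subgroup, and that $H/H_0$ is finitely generated and nilpotent. Then some compact open subgroup is tidy for every element of $H$.
\item \textup{(Willis, \cite[Theorems 6.8 and 6.12]{Wi04}; see~\cite[Section 4.1]{PRW})} Suppose that $H$ is finitely generated and $U$ is tidy for all its elements. Then there are compact subgroups $U^{(0)},\ldots,U^{(q)}$ with $U=U^{(0)}U^{(1)}\cdots U^{(q)}$, and for $1\leq j\leq q$ there are nonzero homomorphisms $\rho_j:H\to\ZZ$ and integers $t_j\geq2$, such that
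$$s(h)=\prod_{j=1}^q t_j^{\max(\rho_j(h),0)}\qquad\text{for all }h\in H.$$
Every $h\in H$ stabilizes $U^{(0)}$, and $h$ stabilizes $U^{(j)}$ if $\rho_j(h)=0$.
\end{enumerate}
\end{fact}

\subsection{The main theorem}

Suppose that $k\subsetneq L\subseteq\Omega$ and that $A:=\ZZ^2$ acts on the field $L$ by automorphisms mapping $k$ onto itself. A \emph{lift} of $a\in A$ is an element of $G^*$ which restricts to $a$ on $L$. The proof of the following theorem is completed at the end of Section~\ref{ram}.

\begin{theorem}
\label{main}
Suppose that no nonzero element of $A$ fixes an element of $L\smallsetminus k$. Then there are a function field $K\subseteq L$ and weights $\nu$ on $X_K$ whose orbifold structure $J$ is preserved by every lift of every element of $A$.

If moreover $k=\CC$ and $A$ acts trivially on $\CC$, then
\begin{enumerate}
\item $J\subseteq J'$ for every orbifold structure $J'$ preserved by a lift of a nonzero element of $A$, and
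\item $(X_K,\nu)$ is uniformized by the plane, or by the disc with an arithmetic group.
\end{enumerate}
\end{theorem}

\section*{Outline of the technical Sections~\ref{decomp}--\ref{ram}}

The weight $\nu(x)$ will be the ramification index over $K$ of the compositum of all the fields $a(K)$, at a random place above $x$. We must show that this index is almost surely constant, and that it is $1$ for all but finitely many $x$. In Section~\ref{decomp} we choose $K$ and obtain a family of commuting Markov chains on $X_K$. Our estimates fail on any finite set which traps one of these chains, so in Section~\ref{finite} we collect the relevant traps into one finite invariant set, whose points receive weight $\infty$. In Section~\ref{ram} we prove the two assertions about $\nu$. The hypothesis of Theorem~\ref{main} is in force throughout these three sections.

\section{Decompositions and swaps}
\label{decomp}

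\subsection{Choosing the curve}

\begin{nota}
Given a function field $K\subseteq L$ and $a\in A$, put $K_a:=a(K)$ and $d(a):=[K_0K_a:K_0]$, so that $[K_aK_b:K_a]=d(b-a)$. Put $X:=X_K$ and $I_a(v):=I_{K_a}(v)$. Let $x_a(v)\in X$ be the point below $\tilde a^{-1}v$, where $\tilde a$ is any lift of $a$. It depends only on the restriction of $v$ to $K_a$, and $x_{a+b}(v)=x_b(\tilde a^{-1}v)$.
\end{nota}

\begin{prop}
\label{goodfield}
There are a function field $K\subseteq L$, nonzero homomorphisms $\rho_1,\ldots,\rho_q:A\to\ZZ$, and integers $t_j\geq2$ such that
\begin{enumerate}
\item $d(a)=\prod_j t_j^{\max(\rho_j(a),0)}$ for all $a\in A$, and
\item $U_K$ is generated by the groups $\bigcap_{n\in\ZZ}U_{K_{na}}$ with $a\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the group of all lifts of elements of $A$, acting on $G$ by conjugation. Its normal subgroup $C:=\Gal(\Omega/L)$ lies in a compact open subgroup of $G$, and $H/C$ is a quotient of $A$. By Fact~\ref{flat}(1), some $U$ is tidy for all of $H$. The elements of $C$ have scale one, so $C$ normalizes $U$. For $h\in H$ we have
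$$[h(U)C:h(U)C\cap UC]\leq[h(U):h(U)\cap U],$$
so $UC$ is tidy as well. We may therefore assume that $U=U_K$ with $K\subseteq L$.

Apply Fact~\ref{flat}(2) to the group generated by lifts $\sigma,\tau$ of the standard basis of $A$. For $a=(m,n)$ we have $d(a)=s((\sigma^m\tau^n)^{-1})$, which gives (1) after changing the signs of the $\rho_j$. Since $A$ has rank two, each $\rho_j$ vanishes at some $a\neq0$. A lift of this $a$ normalizes $U^{(j)}$, so $U^{(j)}\subseteq U_{K_{na}}$ for all $n$. The same holds for $U^{(0)}$ with any $a$, and (2) follows.
\end{proof}

We fix these data, and first dispose of a degenerate case.

\begin{prop}
\label{degenerate}
Theorem~\ref{main} holds if all the $\rho_j$ vanish at some $a\neq0$.
\end{prop}

\begin{proof}
Here $d(a)=d(-a)=1$, so $K_a=K$ and $a$ permutes the points of $X$. Let $E$ be the set of its periodic points. Suppose that $E$ is infinite, and take distinct $x,x'\in E$. In a Riemann--Roch space $H^0(X,nx)$ of dimension at least two, the functions vanishing to the highest order at $x'$ are the multiples of one nonconstant function $f$. Scale $f$ so that $f(x'')=1$ for some $x''\in E$. A nonzero multiple of $a$ fixes $x$, $x'$ and $x''$, and hence fixes $f$, contrary to hypothesis. So $E$ is finite. Let $\nu$ be $\infty$ on $E$ and $1$ elsewhere.

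For $b\in A$, the fields $K_0$, $K_b$ and $K_0K_b$ are $a$-stable. The ramification points of $K_0K_b$ over $K_0$ or over $K_b$ form a finite $a$-invariant set, so they are periodic. A point of $X_{K_0K_b}$ is periodic if and only if either of its two images is. By Lemma~\ref{orbi}(1), the lifts of $b$ preserve $J$.

Now let $A$ act trivially on $k=\CC$. Then $a$ is an automorphism of $X$ of infinite order, so $X\smallsetminus E$ is a one-dimensional algebraic group on which $a$ is a translation. This gives (2). The correspondence defined by $b$ is irreducible and invariant under $(a,a)$, so it is the graph of a translation. For $b\neq0$ this translation has infinite order, by hypothesis. If a lift of $b\neq 0$ preserves $J'$, then by Lemma~\ref{orbi}(3) the places at which $J$ and $J'$ differ lie above a finite $b$-invariant subset of $X$, hence above $E$. There $J$ is trivial, which gives (1).
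\end{proof}

\begin{reduction}
Until the end of Section~\ref{ram}, we assume that the $\rho_j$ have no common zero other than $0$.
\end{reduction}

\subsection{Swaps}

\begin{definition}
The lines $\rho_j=0$ in $\RR^2$ are the \emph{walls}. There are at least two of them, and they cut the plane into closed sectors, the \emph{chambers}. Elements $a,b\in A$ are \emph{aligned} if they lie in a common chamber, that is, if $\rho_j(a)\rho_j(b)\geq0$ for all $j$. We say that $c$ is \emph{between} $c'$ and $c''$ if $c-c'$ and $c''-c$ are aligned. We put $\Delta(a):=d(a)/d(-a)$.
\end{definition}

By Proposition~\ref{goodfield}(1), $\Delta$ is a homomorphism, and $d(a)d(-a)>1$ for $a\neq0$.

\begin{lemma}
\label{swap}
If $a$ and $b$ are aligned, then $K_a\subseteq K_0K_{a+b}$, and the fields $K_0K_a$ and $K_aK_{a+b}$ are linearly disjoint over $K_a$. Consequently $K_c\subseteq K_{c'}K_{c''}$ whenever $c$ is between $c'$ and $c''$.
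\end{lemma}

\begin{proof}
We have $d(a+b)\leq[K_0K_aK_{a+b}:K_0]\leq d(a)d(b)=d(a+b)$.
\end{proof}

Thus the correspondence of $a+b$ factors through those of $a$ and $b$ in either order. This is our replacement for a Ritt swap.

\begin{nota}
For $x\in X$, let $\mm_x$ be the $U_K$-invariant probability measure on the places above $x$, and put $\mm:=\sum_x\mm_x$. For $a\in A$ put
$$M_a(x,x'):=\mm_x\{v:x_a(v)=x'\}.$$
\end{nota}

Suppose that $K'\supseteq K$ and that $y\in X_{K'}$ has ramification index $e$ over $K$. Then
\begin{equation}
\label{mass}
\mm\{v : v\text{ lies above }y\}=e/[K':K].
\end{equation}
On this set, $\mm$ is a multiple of the $U_{K'}$-invariant probability measure. It follows that the class of null sets does not depend on $K$, and so is preserved by $G^*$. Each row and each column of $M_a$ has finitely many nonzero entries, and $M_a(x,x')>0$ if and only if $M_{-a}(x',x)>0$.

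\begin{lemma}
\label{markov}
If $a$ and $b$ are aligned, then $M_aM_b=M_{a+b}=M_bM_a$. For every $a$, the sequence $(x_{na})_{n\geq0}$ is a Markov chain under $\mm_x$, with transition matrix $M_a$.
\end{lemma}

\begin{proof}
Conditioned on its restriction to $K_0K_a$, the place $v$ is distributed as $uv_0$, with $v_0$ fixed and $u$ Haar distributed in $U_{K_0K_a}$. By Lemma~\ref{swap}, $u^{-1}$ restricts to a uniformly distributed $K_a$-embedding of $K_aK_{a+b}$, just as it would for $u$ Haar distributed in $U_{K_a}$. So the conditional law of $x_{a+b}(v)$ is $M_b(x_a(v),\cdot)$. This gives the first assertion. For the second, apply this to $na$ and $a$, noting that $K_0K_{na}$ contains $K_{ja}$ for $0\leq j\leq n$.
\end{proof}

\section{Finite orbits}
\label{finite}

In this section we find the finite sets in which the chains of Lemma~\ref{markov} can be trapped.

\begin{definition}
Let $Y_a$ be the curve of $K_0K_a$, and let $\pi_1,\pi_2:Y_a\to X$ be the maps on points induced by $x_0$ and $x_a$. We regard $y\in Y_a$ as an \emph{$a$-edge} from $\pi_1y$ to $\pi_2y$. A subset of $X$ is \emph{$a$-closed} if no $a$-edge leaves it. Let $E_a$ be the union of the finite $a$-closed sets, and $R_a\subseteq E_a$ the union of the minimal nonempty ones.
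\end{definition}

For correspondences which do not move the constants, the bounds in the next lemma are essentially due to Bella\"iche~\cite{Be}. We use a different argument in the balanced case, since it must tolerate the action on $k$.

\begin{lemma}
\label{count}
Let $a\neq0$. If $\Delta(a)>1$, then $E_a$ is finite. If $\Delta(a)=1$, then $R_a$ is finite, and only finitely many $a$-edges enter $E_a$ from outside.
\end{lemma}

\begin{proof}
Let $r:=\sum_{y \in Y_a}(e_1(y)-1)$ be the total ramification of $\pi_1$. For a finite $a$-closed set $F$ we have $\pi_1^{-1}F\subseteq\pi_2^{-1}F$, and the number of edges entering $F$ from outside is
$$0\leq|\pi_2^{-1}F|-|\pi_1^{-1}F|\leq(d(-a)-d(a))|F|+r.$$
If $\Delta(a)>1$, then $|F|\leq r$, so $E_a$ is finite. If $\Delta(a)=1$, then at most $r$ edges enter any such $F$, and so at most $r$ enter $E_a$.

Suppose that $\Delta(a)=1$, and put $d:=d(a)>1$. The minimal finite $a$-closed sets are disjoint, so all but finitely many contain no branch point of $\pi_1$. Let $F$ be one of these. For $v$ above $F$ we have $I_0(v)\subseteq I_a(v)\subseteq I_{2a}(v)\subseteq\cdots$. Hence exactly $d^n|F|$ points of $Y_{na}$ lie above $F$, and they are $na$-edges from $F$ to $F$. Let $N_{x,x'}$ be the number of these edges from $x$ to $x'$. By the Cauchy--Schwarz inequality,
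$$\sum_{x,x'\in F}N_{x,x'}(N_{x,x'}-1)\geq d^{2n}-d^n|F|.$$

The curve $Y_{na}$ maps birationally onto a curve $Z\subseteq X_{K_0}\times X_{K_{na}}$ of bidegree $(d^n,d^n)$, which has multiplicity at least $N_{x,x'}$ at the point corresponding to $(x,x')$. Both factors have the genus $g$ of $X$. The Castelnuovo--Severi inequality $Z^2\leq2d^{2n}$ and adjunction give
$$\sum_{z\in Z}\operatorname{mult}_z(Z)(\operatorname{mult}_z(Z)-1)\leq2p_a(Z)\leq2d^{2n}+(4g-4)d^n+2.$$
Letting $n$ tend to infinity, we see that there are at most two such sets $F$.
\end{proof}

\begin{lemma}
\label{closed}
If $a$ and $b$ are aligned, then $E_a$ and $R_a$ are $b$-closed.
\end{lemma}

\begin{proof}
As $M_a$ and $M_b$ commute, the endpoints of the $b$-edges starting in a finite $a$-closed set form a finite $a$-closed set. This proves the claim for $E_a$. By the theory of finite Markov chains, $R_a$ is the union of the supports of the finitely supported probability vectors $p$ with $pM_a=p$. If $p$ is such a vector, then so is $pM_b$.
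\end{proof}

\begin{Rk}
\label{chain}
Any two nonzero elements of $A$ with $\Delta\geq1$ are joined by a finite sequence of such elements in which consecutive terms are aligned. Indeed, rotate one into the other inside the region $\Delta\geq1$, which is a half-plane or the whole plane, and record a nonzero lattice point on each wall met on the way.
\end{Rk}

\begin{lemma}
\label{balanced}
If $a\neq0$ and $\Delta(a)=1$, then $E_a$ is finite.
\end{lemma}

\begin{proof}
Say that $v$ is \emph{$c$-trapped} if $\{x_{nc}(v):n\geq0\}$ is finite. Almost surely, a Markov chain with finite range ends in a minimal finite closed set. So almost every $c$-trapped $v$ has $x_{nc}(v)\in R_c$ for some $n$.

Suppose that $c\neq0$, that $\Delta(c)\geq1$, and that $c'$ is aligned with $c$. Then $R_c$ is finite and $c'$-closed, by Lemmas~\ref{count} and~\ref{closed}. If $x_{nc}(v)\in R_c$, then $\{x_{nc+jc'}(v):j\geq0\}$ is finite. Since finitely many $nc$-edges end at each point, $v$ is then $c'$-trapped. Applying Remark~\ref{chain} to $a$ and $-a$, we conclude that almost every $a$-trapped place is $(-a)$-trapped. In particular, from each point of $E_a$ one can reach $R_{-a}$ by following $a$-edges backwards.

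By Lemma~\ref{count}, some finite $a$-closed set $F$ contains $R_{-a}\cap E_a$ and the endpoints of all edges entering $E_a$ from outside. An edge ending in $E_a\smallsetminus F$ must then start in $E_a\smallsetminus F$. So $R_{-a}$ cannot be reached backwards from $E_a\smallsetminus F$, and this set is empty.
\end{proof}

\begin{prop}
\label{cusps}
There is a finite set $E\subseteq X$ which is $c$-closed for every $c\in A$ and equals $E_a$ for every $a\neq0$ with $\Delta(a)\geq1$.
\end{prop}

\begin{proof}
If $a$ and $b$ are nonzero and aligned, with $\Delta(a),\Delta(b)\geq1$, then $E_a$ is finite and $b$-closed, so $E_a\subseteq E_b$. By symmetry and Remark~\ref{chain}, all these sets are equal to one finite set $E$.

The $c\in A$ for which $E$ is $c$-closed form a monoid containing $\{\Delta\geq1\}$. If $\Delta$ is trivial, we are done. Otherwise, going once around the walls, we find nonzero aligned $a$ and $b$ with $\Delta(a)\geq1>\Delta(b)$. The monoid contains $b$ by Lemma~\ref{closed}. It then contains every $c$, since $c=(c-nb)+nb$ and $\Delta(c-nb)\geq1$ for large $n$.
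\end{proof}

In particular, for each $v$ either all of the points $x_c(v)$ lie in $E$ or none does.

\begin{definition}
A place $v$ is \emph{free} if $\{x_{na}(v):n\in\ZZ\}$ is infinite for every $a\neq0$.
\end{definition}

\begin{corollary}
\label{escape}
\begin{enumerate}
\item Almost every place above $X\smallsetminus E$ is free.
\item Let $B\subseteq X\smallsetminus E$ be finite, and let $a\neq0$ with $\Delta(a)\geq1$. Then there are $C>0$ and $\kappa<1$ such that for all $n$,
$$\mm\{v:x_{ja}(v)\in B\text{ for }0\leq j\leq n\}\leq C\kappa^n.$$
\end{enumerate}
\end{corollary}

\begin{proof}
The set $B$ has no nonempty $a$-closed subset. So from each of its points the chain leaves $B$ within $|B|$ steps with positive probability, and (2) follows. In (1) it is enough to consider $a$ with $\Delta(a)\geq1$. Only countably many finite sets $B$ can be reached from a given point, so (1) follows from (2).
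\end{proof}

\section{Ramification}
\label{ram}

We now construct the weights. Put $I_A(v):=\bigcap_{a\in A}I_a(v)$.

\subsection{The weights}

The first lemma says that, at a free place, all of the ramification is visible along any one line.

\begin{lemma}
\label{line}
If $v$ is free and $a\neq0$, then $I_A(v)=\bigcap_{n\in\ZZ}I_{na}(v)$.
\end{lemma}

\begin{proof}
Let $\gamma$ lie in the right-hand side, and let $b\in A$. As $v$ is free, some $x_{na}(v)$ is not a branch point of $K_0K_b/K_0$. Changing the sign of $a$, we may take $n\geq0$. Then $I_{na}(v)\subseteq I_{na+b}(v)$, so $\gamma$ fixes $K_{na+b}$ pointwise. For large $N$, the elements $b+Na$ and $na$ are aligned, so $b$ is between $-Na$ and $na+b$. By Lemma~\ref{swap}, $\gamma$ fixes $K_b$ pointwise.
\end{proof}

The next proof is modelled on Hopf's argument for ergodicity, as it is used along singular directions in higher rank dynamics~\cite{KS}.

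\begin{prop}
\label{constant}
For $x\in X\smallsetminus E$, the index $[I_0(v):I_A(v)]\in\ZZ_+\cup\{\infty\}$ takes a single value $\nu(x)$ for $\mm_x$-almost all $v$.
\end{prop}

\begin{proof}
Call this index $e(v)$. It is a pointwise limit of locally constant functions of $v$. Suppose that $a\neq0$ and $u\in\bigcap_nU_{K_{na}}$. Conjugation by $u$ takes $I_{na}(v)$ to $I_{na}(uv)$ for every $n$. By Lemma~\ref{line}, $e(uv)=e(v)$ whenever $v$ and $uv$ are both free, and so for almost all $v$. By Proposition~\ref{goodfield}(2), the same holds for every $u\in U_K$. As $U_K$ is transitive on the places above $x$, Fubini's theorem finishes the proof.
\end{proof}

We set $\nu(x):=\infty$ for $x\in E$.

\subsection{Finiteness of the support}

Put
$$F(v):=\{c\in A:I_0(v)\subseteq I_c(v)\}.$$
This set contains $0$, and by Lemma~\ref{swap} it contains every point between two of its points. If $c_1,\ldots,c_n\in F(v)$, then $K_0K_{c_1}\cdots K_{c_n}$ is unramified over $K_0$ at $v$.

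\begin{prop}
\label{support}
We have $\nu(x)=1$ for all but finitely many $x$.
\end{prop}

\begin{proof}
By Lemma~\ref{line}, if $v$ is free and $F(v)$ contains $\ZZ a$ for some $a\neq0$, then $I_0(v)=I_A(v)$. Each $x\notin E$ with $\nu(x)>1$ therefore contributes mass one to the set of places above $X\smallsetminus E$ with $\ZZ a\not\subseteq F(v)$. It suffices to find $a\neq0$ for which this set has finite measure.

\emph{Case 1: $\Delta$ is nontrivial.} Let $b\in A$ satisfy $\Delta(b)>1$, and let $B$ be the branch locus of $K_0K_b/K_0$. If $\NN b\not\subseteq F(v)$, there is an $n\geq0$ with $nb\in F(v)$ and $(n+1)b\notin F(v)$. Then $x_{nb}(v)\in B$, and $K_0K_{nb}/K_0$ is unramified at $v$. At most $|B|\,d(-nb)$ points of $Y_{nb}$ have these two properties, and by~\eqref{mass} each has mass $1/d(nb)$. Hence
$$\mm\{v:\NN b\not\subseteq F(v)\}\leq|B|\sum_{n\geq0}\Delta(b)^{-n}<\infty.$$

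If $b$ is interior to a chamber, then every lattice point of that chamber is between $0$ and a large multiple of $b$. Choose such a $b$ with $\Delta(b)>1$ in each chamber which meets the open half-plane $\Delta>1$. Outside a set of finite measure, $F(v)$ contains the lattice points of all these chambers. Their union is the plane, or a sector with rational sides and angle at least $\pi$. So it contains some $\ZZ a$ with $a\neq0$.

\emph{Case 2: $\Delta$ is trivial.} List the primitive lattice vectors on the walls in cyclic order as $a_i$, $i\in\ZZ/2\ell\ZZ$. Then $a_{i+\ell}=-a_i$, and $a_i$ is aligned with $a_{i+1}$. Put
$$w_i:=-(a_i+\cdots+a_{i+\ell-1}).$$
The $w_i$ are nonzero and satisfy $w_{i+1}=w_i+2a_i$, so they are the vertices of a polygon with sides parallel to the walls. Let $\cE_n$ be the set of places above $X\smallsetminus E$ such that $nw_i\in F(v)$ for all $i$. Every place above $X\smallsetminus E$ lies in $\cE_0$. Since $w_{1+\ell}=-w_1$, a place lying in every $\cE_n$ has $\ZZ w_1\subseteq F(v)$. We must therefore show that $\sum_n\mm(\cE_n\smallsetminus\cE_{n+1})$ converges.

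Let $B$ be the set of points outside $E$ which are branch points of some $K_0K_{w_i}/K_0$. We claim that for each $v\in\cE_n\smallsetminus\cE_{n+1}$ there is an $i$ such that
\begin{equation}
\label{side}
x_{nw_i+ja_i}(v)\in B\qquad\text{for all }0\leq j\leq2n.
\end{equation}
The points $nw_i+ja_i$ are between $nw_i$ and $nw_{i+1}$, so they lie in $F(v)$. If~\eqref{side} fails for each $i$, say at $j=j_i$, then $p_i:=(n+1)w_i+j_ia_i$ lies in $F(v)$. Now
$$(n+1)w_{i+1}-p_i=(2n+2-j_i)a_i,\qquad p_{i+1}-(n+1)w_{i+1}=j_{i+1}a_{i+1}.$$
So $(n+1)w_{i+1}$ is between $p_i$ and $p_{i+1}$ for every $i$, and $v\in\cE_{n+1}$. This proves the claim.

Fix $i$, and put $c:=nw_i$, $c':=nw_{i+1}$ and $K':=K_0K_cK_{c'}$. Condition~\eqref{side} depends only on the restriction of $v$ to $K_cK_{c'}$. Apply Corollary~\ref{escape}(2) to $a_i$, transported by a lift of $c$. By~\eqref{mass}, each point of $X_{K'}$ has mass at least $1/[K':K_c]$ for the transported measure. So at most $C\kappa^{2n}[K':K_c]$ points of $X_{K'}$ satisfy~\eqref{side}, with $C$ and $\kappa<1$ independent of $n$.

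If $v\in\cE_n$, then the point of $X_{K'}$ below $v$ is unramified over $K_0$, so it has $\mm$-mass $1/[K':K_0]$. Finally, $[K':K_0]=\Delta(c)[K':K_c]=[K':K_c]$. Summing over $i$, with the largest of the constants, we obtain $\mm(\cE_n\smallsetminus\cE_{n+1})\leq2\ell C\kappa^{2n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{support}, $(X,\nu)$ is an orbifold. Let $y$ be an $a$-edge from $x$ to $x'$, with ramification indices $e_1$ and $e_2$. If one of $x,x'$ lies in $E$, then both do, and both weights are infinite. Otherwise, since null sets are preserved by $G^*$, almost every $v$ above $y$ satisfies $\nu(x)=[I_0(v):I_A(v)]$ and $\nu(x')=[I_a(v):I_A(v)]$. Hence
$$\nu(x)/e_1=[I_0(v)\cap I_a(v):I_A(v)]=\nu(x')/e_2.$$
By Lemma~\ref{orbi}(1), the lifts of $a$ preserve $J$.

Suppose that a lift of $a\neq0$ preserves $J'$. The set $D$ of places at which $J$ and $J'$ differ is invariant under this lift and lies above a finite subset of $X$. So it contains no free place. By Lemma~\ref{orbi}(3), $D$ is a union of fibres above points of a finite cover of $X$, and each such fibre has positive measure. By Corollary~\ref{escape}(1), $D$ lies above $E$, where $J$ is trivial. This proves (1).

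The \'etale correspondences defined by the elements of $A$ have unbounded degrees $d(a)$. So the orbifold has coverings of arbitrarily large degree, and is uniformized by the plane or the disc with a group of infinite index in its commensurator. Fact~\ref{uniformization} gives (2).
\end{proof}

\section{Classification of commuting pairs from skew twists}
\label{classification}

In this section $k=\CC$, and all automorphisms fix $\CC$ pointwise. We begin with power series, where the commuting automorphisms are given, and then turn to correspondences, where they have to be found.

\subsection{Algebraic functions}

\begin{theorem}
\label{germs}
Let $\phi,\psi\in z\CC[[z]]$ be nonzero commuting algebraic power series for which the series $\phi^{\circ m}\circ\psi^{\circ n}$, $(m,n)\in\NN^2$, are pairwise distinct. Then there are an orbifold $(X,\nu)$ and a nonconstant algebraic germ $h:(\CC,0)\to X$ such that $(h,h\circ\phi)$ and $(h,h\circ\psi)$ are branches of two affine correspondences, or of two Hecke correspondences, on $(X,\nu)$.
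\end{theorem}

\begin{proof}
Substitution of $\phi$ and of $\psi$ gives commuting endomorphisms $\sigma$ and $\tau$ of the field $L_0$ of algebraic Laurent series. They extend to commuting automorphisms of the direct limit $L$ of $L_0$ under $\sigma\tau$. This field has transcendence degree one, so we may embed it in $\Omega$.

If a nonzero element of $A$ fixed a nonconstant $f\in L$, then $z$, being algebraic over $\CC(f)$, would have a finite orbit under it. We would get $\sigma^m\tau^nz=z$ with $(m,n)\neq(0,0)$, and applying a large power of $\sigma\tau$ would contradict our hypothesis. So Theorem~\ref{main} applies. Replacing $K$ by its image under a large power of $\sigma\tau$, we may assume that $K\subseteq L_0$. This inclusion is the germ $h$. The conclusion follows from Lemma~\ref{orbi}(1), Theorem~\ref{main}(2) and Fact~\ref{uniformization}.
\end{proof}

\subsection{Skew twists}

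We need a closing lemma. A version of it appears in~\cite{CRW}.

\begin{lemma}
\label{closing}
Let $V$ be tidy above for an element $g$ of a totally disconnected, locally compact group $\Lambda$. If $g'\in VgV$, then $u^{-1}g'u\in gV_0$ for some $u\in V$.
\end{lemma}

\begin{proof}
Consider the directed graph on $\Lambda/V$ with edges $(xV,xgV)$. The group $V_-$ fixes the vertices $g^{-n}V$ for $n\geq0$. It is transitive on the successors of $V$, because $V=V_-V_+$ and $V_+$ fixes $gV$. By induction, $\Lambda$ is transitive on the directed paths of each finite length. By compactness, some $u\in V$ satisfies $g'^{\,n}V=ug^nV$ for all $n\in\ZZ$. Then $g^{-1}u^{-1}g'u$ fixes every $g^nV$, so it lies in $V_0$.
\end{proof}

For $\sigma\in G$, let $\Pi(\sigma)$ be the group generated by $\sigma$ and by all compact subgroups $V$ with $\sigma V\sigma^{-1}\subseteq V$ or $\sigma^{-1}V\sigma\subseteq V$. The next proposition extends Theorem~\ref{main} to automorphisms which commute up to a bounded error. The first half of its proof is related to a construction of Willis~\cite{Wi23}.

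\begin{prop}
\label{levi}
Let $\sigma,\tau\in G$. Suppose that $\{\sigma^n\tau\sigma^{-n}:n\in\ZZ\}$ is bounded, and that $\{\sigma^{pn}\tau^{qn}:n\in\ZZ\}$ is unbounded for every $(p,q)\neq(0,0)$ in $\ZZ^2$. Then there is a smallest orbifold structure preserved by $\Pi(\sigma)$, and $\tau$ preserves it.
\end{prop}

\begin{proof}
Let $\Lambda$ be the group of all $g\in G$ for which $\{\sigma^ng\sigma^{-n}:n\in\ZZ\}$ is bounded. By Fact~\ref{tidy}(2), it meets a subgroup tidy for $\sigma$ in a compact group $W$ normalized by $\sigma$. Hence $\Lambda$ is closed, $W$ is open in $\Lambda$, and conjugation by $\sigma$ has finite orbits on $\Lambda/W$.

Choose $r$ so that $W':=\bigcap_{i=0}^r\tau^iW\tau^{-i}$ is tidy above for $\tau$ in $\Lambda$. Choose $N>0$ so that conjugation by $\sigma^N$ fixes the cosets $\tau^iW$ for $0\leq i\leq r+1$. Then $\tau^{-1}\sigma^N\tau\sigma^{-N}$ fixes $\tau^iW$ for $0\leq i\leq r$, which means that $\sigma^N\tau\sigma^{-N}\in\tau W'$. By Lemma~\ref{closing}, there is $\sigma_1\in W\sigma^N$ with
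$$\sigma_1\tau\sigma_1^{-1}\in\tau C,\qquad\text{where } C:=\bigcap_{i\in\ZZ}\tau^iW\tau^{-i}.$$
Since $\sigma_1$ normalizes $W$ and $\sigma_1\tau^i\sigma_1^{-1}\in\tau^iC$ for all $i$, it normalizes $C$. So $\sigma_1$ and $\tau$ induce commuting automorphisms of the fixed field $L$ of $C$.

We have $\sigma_1^n\in W\sigma^{Nn}$ for all $n$. If $\sigma_1^p\tau^q$ fixed a nonconstant $f\in L$, then every $\sigma^{Npn}\tau^{qn}$ would lie in the compact set $WU_{\CC(f)}$, forcing $p=q=0$. Theorem~\ref{main} therefore gives a structure $J$ preserved by $\sigma_1$ and $\tau$, and contained in every structure preserved by a nonzero power of $\sigma_1$. As $\sigma_1\in\Pi(\sigma)$, it remains to show that $\Pi(\sigma)$ preserves $J$.

Let $V$ be a compact subgroup with $\sigma V\sigma^{-1}\subseteq V$, and let $u\in V$. For $n\geq0$, the structure $\sigma_1^nuJ=\sigma_1^nu\sigma_1^{-n}J$ lies in the finite set $WVW\cdot J$. So $uJ$ is preserved by a nonzero power of $\sigma_1$, and $J\subseteq uJ$. Some positive power of $u$ preserves $J$, so $J=uJ$. The case $\sigma^{-1}V\sigma\subseteq V$ is the same with $n\leq0$.

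In particular $W$ preserves $J$, and therefore so does $\sigma^N$. Then $\sigma J$ is preserved by $W$ and $\sigma^N$, hence by $\sigma_1$. Thus $J\subseteq\sigma J\subseteq\cdots\subseteq\sigma^NJ=J$.
\end{proof}

\begin{theorem}
\label{global}
Let $S$ and $T$ be correspondences on $X$ with $S\circ T=T\circ S$. Suppose that no two of the correspondences $S^m\circ T^n$, $(m,n)\in\NN^2$, share a component.
\begin{enumerate}
\item Let $Z$ be a component of $S^m\circ T^n$ with $m,n\geq1$. Then there are an orbifold $(X_1,\nu)$, nonconstant maps $X\leftarrow X'\to X_1$, and an irreducible correspondence on $X'$ whose image on $X$ is $Z$ and whose image on $X_1$ is \'etale.
\item If $T$ is totally irreducible, then there are an orbifold $(X_1,\nu)$ and a nonconstant map $X\to X_1$ under which the images of $S$ and $T$ are \'etale.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $X=X_K$ and $U=U_K$. We first observe that the unboundedness hypothesis of Proposition~\ref{levi} holds whenever $\sigma\in[S]^i[T]$ and $\tau\in[S]^j$ with $i\geq0$ and $j\geq1$. Suppose that it fails for $(p,q)$, where we may take $q\geq0$. Then $\sigma^{pn}\tau^{qn}U=\sigma^{pn'}\tau^{qn'}U$ for some $n>n'>0$. Multiplying on the left by a large power of $\sigma$, we find a common component of two composites of $S$ and $T$. Their exponents differ by $(n-n')(pi+qj,p)\neq(0,0)$, contrary to hypothesis.

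(1) Replacing $S$ and $T$ by iterates, we may take $m=n=1$. Choose $\sigma_0\in[Z]\subseteq[S][T]$. Given $\sigma_i\in[S][T]$, write $\sigma_i=s_it_i$ with $s_i\in[S]$ and $t_i\in[T]$, and form the skew twist
$$\sigma_{i+1}:=t_is_i=s_i^{-1}\sigma_is_i\in[T][S]=[S][T].$$
The set $[S][T]$ is compact, so this sequence has an accumulation point $\sigma\in[S][T]$. Let $V\subseteq U$ be tidy above for $\sigma$, and choose $i<j$ with $\sigma_i,\sigma_j\in\sigma V$. By Lemma~\ref{closing}, there are $u,u'\in V$ such that $u^{-1}\sigma_iu$ and $u'^{-1}\sigma_ju'$ lie in $\sigma V_0$. These two elements are conjugate by
$$\tau:=u^{-1}s_i\cdots s_{j-1}u'\in[S]^{j-i}.$$
Their $n$th powers lie in $\sigma^nV_0$, so $\sigma^{-n}\tau\sigma^n\in V_0\tau V_0$ for all $n\in\ZZ$.

By Proposition~\ref{levi}, $\Pi(\sigma)$ preserves an orbifold structure. This group contains $V=V_-V_+$, and hence contains $\sigma_i$. As $\sigma_0$ is conjugate to $\sigma_i$, it too preserves an orbifold structure, defined on $X_1=X_{K_1}$, say. Take $X':=X_{KK_1}$ with the correspondence defined by $\sigma_0$.

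(2) Choose $\sigma\in[T]$. Total irreducibility says that $G$ is transitive on the directed paths of each finite length in the graph on $G/U$ with edges $(gU,g\sigma U)$. In particular $[T]^n=U\sigma^nU$. Given $u\in U$, compactness provides an element $u_-$ taking the path $(\sigma^nU)_{n\in\ZZ}$ to
$$(\ldots,\sigma^{-1}U,\,U,\,u\sigma U,\,u\sigma^2U,\ldots).$$
Then $u_-\in U_-$ and $u_-^{-1}u\in U_+$. So $U$ is tidy above for $\sigma$, hence for its positive powers, and $[T]=U\sigma U\subseteq\Pi(\sigma)$.

Let $s_0\in[S]$ be arbitrary, and write recursively $s_i\sigma=t_is_{i+1}$ with $t_i\in[T]$ and $s_{i+1}\in[S]$. There are $i$ and $N>0$ with $Us_i=Us_{i+N}$. Then $s_i\sigma^Ns_i^{-1}\in[T]^N=U\sigma^NU$. By Lemma~\ref{closing}, some $\tau\in Us_i$ satisfies $\tau\sigma^{Nn}\tau^{-1}\in\sigma^{Nn}U$ for all $n\in\ZZ$. It follows that $\{\sigma^n\tau\sigma^{-n}:n\in\ZZ\}$ is bounded.

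By Proposition~\ref{levi}, $\tau$ preserves the smallest $\Pi(\sigma)$-invariant structure $J$, which does not depend on $s_0$. Since $s_0\in[T]^iU\tau\sigma^{-i}$, the element $s_0$ preserves $J$ as well. Thus $U$, $[S]$ and $[T]$ all preserve $J$, and we conclude by parts (2) and (1) of Lemma~\ref{orbi}.
\end{proof}

\subsection{Symmetric correspondences}

If $T$ is symmetric, then $T^2$ contains the diagonal, and Theorem~\ref{global} does not apply. For two symmetric correspondences, however, swaps are available in every direction, and the argument of Section~\ref{ram} takes a purely combinatorial form.

\begin{fact}[Bella\"iche, {\cite[Theorem 1]{Be}}]
\label{bellaiche}
Let $T$ be a correspondence on $X$. If infinitely many finite subsets of $X$ are stable under $T$ and its converse, then some nonconstant $f\in\CC(X)$ satisfies $f(x)=f(y)$ for all $(x,y)\in T$.
\end{fact}

\begin{theorem}
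\label{symmetric}
Let $S$ and $T$ be symmetric correspondences on $X$ with $S\circ T=T\circ S$. Suppose that infinitely many curves occur as components of iterates of $S$, that the same is true of $T$, and that only finitely many curves occur for both. Then there are an orbifold $(X_1,\nu)$ and a nonconstant map $X\to X_1$ under which the images of $S$ and $T$ are \'etale.
\end{theorem}

\begin{proof}
Write $X=X_K$. The sets $\cS:=\bigcup_n[S]^n$ and $\cT:=\bigcup_n[T]^n$ are noncompact open subgroups of $G$ containing $U_K$, and $\cG:=\cS\cT=\cT\cS$ is a group. The intersection $V:=\cS\cap\cT$ is compact, so $V=U_{K_1}$ with $K_1\subseteq K$. Put $X_1:=X_{K_1}$.

Make $Z_1:=\cG/\cT$ into a graph by joining $g\cT$ to $gs\cT$ for $s\in[S]$. It is connected, and it is locally finite because $\cT[S]\cT=[S]\cT$. Define $Z_2:=\cG/\cS$ in the same way using $[T]$. As $\cS$ is transitive on $Z_1$, the natural map $\cG/V\to Z_1\times Z_2$ is a bijection.

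For a place $v$ and $z=gV=(z_1,z_2)$, put $I_z:=I_{gK_1}(v)$, and let $x_z\in X_1$ be the point below $g^{-1}v$. Let $r_i\in\ZZ_+\cup\{\infty\}$ be the distance in $Z_i$ from $z_i$ to the nearest vertex moved by $I_z$. The pair $(v,z)$ is determined by $x_z$ up to the action of $\cG$, so $r_i$ is a function of $x_z$. For each $n$, the set $\{x\in X_1:r_i(x)\leq n\}$ is finite. Indeed, it is the branch locus of the cover given by the pointwise stabilizer in $V$ of a ball of radius $n$ in $Z_i$.

We claim that $r_2$ takes finitely many values on $\{r_1<\infty\}$. Let $B:=\{r_1=1\}$. Let $B'$ be the finite set of all points $x_{(y',z_2)}$, for any $v$ and $z_2$, where $y'$ is adjacent to a vertex $y$ with $x_{(y,z_2)}\in B$. Suppose that $1<r_1(x_z)<\infty$, and let $y$ move along a shortest path from $z_1$ to a vertex moved by $I_z$. The point $x_{(y,z_2)}$ enters $B$ no later than at the last vertex fixed by $I_z$. If $y$ and $y'$ are adjacent and neither gives a point of $B$, then each of $I_{(y,z_2)}$ and $I_{(y',z_2)}$ contains the other. So the inertia group, and with it $r_2$, is constant until the path first enters $B$. Hence $r_2(x_z)\in r_2(B')$, which proves the claim. It follows that $\{r_1<\infty,\ r_2<\infty\}$ is finite.

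Next suppose that $r_1(x_z)=n<\infty=r_2(x_z)$, where we may take $z=V$. Then $I_z\subseteq I_{(z_1,y)}$ for every $y\in Z_2$, so all the points $x_{(z_1,y)}$ lie in the finite set $\{r_1\leq n\}$. These are the points $x_{gV}$ with $g\in\cT$. They form the orbit of $x_z$ under the image of $T$ on $X_1$. If there were infinitely many such $x_z$, then by Fact~\ref{bellaiche} the group $\cT$ would fix a nonconstant function, and so would be compact. Thus $\{r_1<\infty=r_2\}$ is finite, and by symmetry so is $\{r_2<\infty=r_1\}$.

We have shown that the compositum $F$ of the fields $gK_1$, $g\in\cG$, is a Galois extension of $K_1$ with finitely many branch points. Let $\nu(x)\in\ZZ_+\cup\{\infty\}$ be its ramification index at $x$. The resulting structure $J$ assigns to $v$ its inertia group in $\Gal(\Omega/F)$ if that group is open in $I_{K_1}(v)$, and the trivial group otherwise. This description is unchanged when $K_1$ is replaced by $gK_1$. So $\cG$ preserves $J$, and Lemma~\ref{orbi}(1) applies.
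\end{proof}

\begin{Rk}
In Theorems~\ref{global} and~\ref{symmetric}, the stabilizer in $G$ of the orbifold structure is unbounded. So $(X_1,\nu)$ has infinitely many irreducible \'etale correspondences. By Fact~\ref{uniformization}, the correspondences obtained on $X_1$ are induced by M\"obius transformations of the sphere, or are affine, or are Hecke correspondences.
\end{Rk}

\section{Applications}
\label{applications}

In this section we apply Theorem~\ref{main} to functions which satisfy two functional equations at once.

\subsection{Functions with two multiplication theorems}

\begin{theorem}
\label{mult}
Let $\lambda,\mu\in\CC^\times$ be multiplicatively independent, and let $f\in\CC((z))$ be nonconstant with $f(\lambda z)$ and $f(\mu z)$ algebraic over $\CC(f(z))$. Then $f$ is algebraic over $\CC(F(cz^r))$ for some $c\in\CC^\times$ and $r\in\QQ_{>0}$, where $F$ is the identity, the exponential, a Weierstrass function, or an automorphic function for an arithmetic lattice in the unit disc.
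\end{theorem}

\begin{proof}
Let $L$ be the algebraic closure of $\CC(f)$ in $\CC((z))$. The substitutions $\sigma:z\mapsto\lambda z$ and $\tau:z\mapsto\mu z$ act on $L$, and no $\sigma^m\tau^n$ with $(m,n)\neq(0,0)$ fixes a nonconstant series. Theorem~\ref{main} gives $K\subseteq L$, that is, a formal germ $h$ at a point $x$ of an orbifold $(X,\nu)$, such that $(h,\sigma h)$ is a branch through $(x,x)$ of an \'etale correspondence. We use the notation of Fact~\ref{uniformization}, and extend $\sigma$ to Puiseux series. As $\lambda$ is not a root of unity, a nonconstant Puiseux series $u$ with $\sigma u\in\CC u+\CC$ is a constant plus a monomial.

Suppose that $\nu(x)<\infty$. Arrange that $\theta(0)=x$, and write $h=\theta(u)$ with $u$ a Puiseux series of positive order. Then $\sigma u=\alpha(u)$ for an automorphism $\alpha$ of the plane or the disc which fixes $0$. Such an $\alpha$ is linear, so $u=cz^r$. The functions in $K$ are therefore $\Gamma$-automorphic functions evaluated at $cz^r$. If $\DD$ is the disc, then $\Gamma$ is arithmetic. If it is the plane, we obtain the first three choices of $F$ according as the translations in $\Gamma$ have rank $0$, $1$ or $2$.

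Suppose that $\nu(x)=\infty$ and $\DD=\CC$. After scaling, $\theta(w)$ is $R(w)$ or $R(e^w)$ for a map $R:\PP^1\to X$. Write $h=R(u)$, where $u$ has nonzero order. In the first case $\sigma u\in\CC u+\CC$. In the second $\sigma u=cu^s$ with $s\in\QQ$, and comparing orders gives $s=1$. In both cases $u$, and hence $f$, is algebraic over $\CC(z)$.

Finally, suppose that $\nu(x)=\infty$ and $\DD$ is the disc. Then $\Gamma$ is arithmetic with a cusp. On the upper half-plane we may take it commensurable with $\operatorname{PSL}_2(\ZZ)$, with $x$ the cusp at infinity. The elements of the commensurator fixing this cusp are the maps $w\mapsto sw+s'$ with $s,s'\in\QQ$ and $s>0$. So the value $u$ of $e^{2\pi iw}$ along $h$ is a Puiseux series of positive order with $\sigma u=\zeta u^s$ for a root of unity $\zeta$. Comparing leading terms shows that $\lambda$ is a root of unity, so this case does not occur.
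\end{proof}

\subsection{Independent difference equations}

As in~\cite{MS}, we first reduce relations among several solutions of a difference equation to relations between two. This reduction is an instance of the trichotomy of Chatzidakis and Hrushovski~\cite{CH99}. We give a direct proof in the form that we need, which involves no extension of the base field.

Call $\sigma\in G^*$ \emph{tame} if $\sigma K=K$ for some function field $K$. A tame automorphism preserves the orbifold structure with $\nu=1$ on $X_K$. Whether the degrees $[K\cdot\sigma^nK:K]$, $n\in\ZZ$, are bounded does not depend on $K$. By Fact~\ref{flat} applied to $\langle\sigma\rangle$, they are bounded exactly when $\sigma$ is tame.

\begin{lemma}
\label{form}
If $\sigma\in G^*$ satisfies $\sigma\omega\in k\omega$ for a nonzero differential $\omega$ of $\Omega$ over $k$, then $\sigma$ preserves an orbifold structure.
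\end{lemma}

\begin{proof}
We may assume that $\sigma$ is not tame. Write $\sigma\omega=c\,\omega$. Every differential on a curve is the pullback of an invariant form on a generalized Jacobian~\cite[Chapter V]{Se}. So $\omega=b^*\eta$, where $\eta$ is an invariant form on a connected commutative algebraic group $B$ and $b\in B(\Omega)$. Take $\dim B$ minimal. In characteristic zero, an invariant form which vanishes on an irreducible curve vanishes on the subgroup generated by the differences of its points. By minimality this subgroup is all of $B$ for the locus of $b$. So the space $W$ of pullbacks of invariant forms by $b$ has dimension $\dim B$.

Let $B'\subseteq B\times B^\sigma$ be generated by the differences of points on the locus of $(b,\sigma b)$. It surjects onto both factors, and on it the pullbacks of $c\eta$ and $\eta^\sigma$ agree. If either projection had a kernel of positive dimension, then $\eta$ or $\eta^\sigma$ would descend to a quotient of smaller dimension, contradicting minimality. So both projections are isogenies, and $\sigma W=W$.

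The ratios of nonzero elements of $W$ generate a finitely generated $\sigma$-stable extension of $k$. Since $\sigma$ is not tame, $\dim B=1$. The locus of $(b,\sigma b)$ is then a coset of $B'$, and is finite and unramified over $B$ and $B^\sigma$. Give weight $1$ to the points of $B$ and weight $\infty$ to its points at infinity, and apply Lemma~\ref{orbi}(1).
\end{proof}

\begin{lemma}
\label{binary}
Let $\sigma$ be an automorphism of an algebraically closed field $\LL\supseteq k$ with $\sigma k=k$. Let $f_0,\ldots,f_n\in\LL$, with $n\geq2$, be a minimal algebraically dependent set over $k$, and suppose that each $\Omega_i:=k(f_i)^\alg$ is $\sigma$-stable. Then $\sigma$ preserves an orbifold structure on $\Omega_1$.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is not tame on $\Omega_1$. Put $k':=k(f_2,\ldots,f_n)^\alg$ and $\Omega':=k'(f_1)^\alg$. Write $df_0=\sum_{i\geq1}h_i\,df_i$. The $h_i\in\Omega'$ are nonzero by minimality. Write $d(\sigma f_i)=j_i\,df_i$ with $j_i\in\Omega_i^\times$. Applying $\sigma$ gives $\sigma(h_i)j_i=j_0h_i$. Hence $h:=h_1/h_2$ satisfies
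\begin{equation}
\label{eigen}
\sigma(h\,df_1)=j_2\,h\,df_1,\qquad j_2\in k'.
\end{equation}

Let $\partial:=d/df_1$ on $\Omega'$ over $k'$, and put $\ell:=\partial h/h$. We claim that $\ell\in\Omega_1$. Let $\Omega''$ be an algebraic closure of the fraction field of $\Omega'\otimes_{\Omega_1}\Omega'$, with an extension of $\sigma\otimes\sigma$. Let $k''$ be the algebraic closure of the compositum of the two copies of $k'$, so that $\Omega''=k''(f_1)^\alg$. As $k''$ and $\Omega_1$ are linearly disjoint over $k$, the degree criterion above shows that $\sigma$ is not tame on $\Omega''$ over $k''$. By~\eqref{eigen}, the quotient $(h\otimes1)/(1\otimes h)$ generates a $\sigma$-stable extension of $k''$, so it lies in $k''$. Hence $\ell\otimes1=1\otimes\ell$, which proves the claim.

The norm $H$ of $h$ to $k'\Omega_1$ satisfies $\partial H=N\ell H$ for some $N\geq1$. Specializing its coefficients from $k'$ to $k$, we obtain a nonzero solution of this equation in $\Omega_1$. Let $h_0\in\Omega_1$ be an $N$th root of that solution. Then $\partial(h/h_0)=0$, so $h/h_0\in k'$. By~\eqref{eigen}, $\sigma(h_0\,df_1)/(h_0\,df_1)$ lies in $k'\cap\Omega_1=k$, and Lemma~\ref{form} applies.
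\end{proof}

\begin{theorem}
\label{independence}
Let $k\subseteq\LL$ be algebraically closed fields of characteristic zero, and let $\sigma,\tau$ be commuting automorphisms of $\LL$ with $\sigma k=\tau k=k$. Suppose that no $\sigma^m\tau^n$ with $(m,n)\neq(0,0)$ fixes an element of $\LL\smallsetminus k$. Let $f\in\LL\smallsetminus k$ be such that $\sigma f$ is algebraic over $k(f)$, and suppose that $\sigma$ preserves no orbifold structure on $k(f)^\alg$. Then $f,\tau f,\tau^2f,\ldots$ are algebraically independent over $k$.
\end{theorem}

\begin{proof}
Put $\Omega:=k(f)^\alg$. Each $\tau^i\Omega$ is $\sigma$-stable, and $\tau^i$ carries the $\sigma$-invariant orbifold structures on $\Omega$ bijectively to those on $\tau^i\Omega$. So there are none on any $\tau^i\Omega$. If the $\tau^if$ are dependent, then by Lemma~\ref{binary} a minimal dependent subset has two elements. Thus $\tau^r\Omega=\Omega$ for some $r>0$. Theorem~\ref{main}, applied to $\sigma$ and $\tau^r$ on $L=\Omega$, now gives an orbifold structure preserved by $\sigma$, a contradiction.
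\end{proof}

\begin{Rk}
The hypothesis on the operators holds in the field of Puiseux series over $k=\CC(z)^\alg$ for the Mahler operators $z\mapsto z^p$ and $z\mapsto z^q$, and for the dilations $z\mapsto pz$ and $z\mapsto qz$, whenever $p$ and $q$ are multiplicatively independent.

The hypothesis on $f$ holds when $\sigma f=P(f)$ for a polynomial $P$ of degree at least two which is disintegrated in the sense of~\cite{MS}. Indeed, the two degrees of $\sigma$ are then unequal on every curve, so an invariant orbifold would have Euler characteristic zero. It would be a quotient of the multiplicative group or of an elliptic curve, and the group law would contradict disintegration. This is the case treated in~\cite{MNS}.
\end{Rk}

\end{document}
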